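\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title[Geometric quiver Hecke superalgebras]{A geometric setting for quiver Hecke superalgebras}
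\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quiver Hecke superalgebra, odd nilHecke algebra, covering algebra, categorification, matrix factorization}
\subjclass{17B37, 14F08, 16G20}

\begin{document}
\begin{abstract}
Every quiver Hecke superalgebra, and in particular every KLR algebra of symmetrizable type, is realized as an extension algebra of matrix factorizations on a space of quiver representations. The cyclotomic quotients whose weight is even at the odd vertices are realized on smooth varieties. In finite type, including $\mathfrak{osp}(1|2n)$, the derived category of the superalgebra is identified with a category of matrix factorizations defined by a weight condition alone.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Lusztig \cite{L91,L93} constructed the negative half of a quantum group from perverse sheaves on spaces of quiver representations. For a symmetric Cartan matrix, Varagnolo--Vasserot \cite{VV11} and Rouquier \cite{R12} identified the extension algebra of his sheaves with the KLR algebra of \cite{KL09,R08}. KLR algebras exist for every symmetrizable Cartan matrix. They belong to the larger family of quiver Hecke superalgebras $R(\nu)$ of Kang--Kashiwara--Tsuchioka \cite{KKT}, which includes the odd nilHecke algebra of Ellis--Khovanov--Lauda \cite{EKL}. By Hill--Wang \cite{HW} and Kang--Kashiwara--Oh \cite{KKO13,KKO14}, these superalgebras and their cyclotomic quotients categorify the negative half and the highest weight modules of a covering algebra. The covering algebra has parameters $q$ and $\pi$, with $\pi^2=1$, and interpolates between a quantum group and a quantum supergroup.

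One would like a geometry that produces these superalgebras in the way that Lusztig's geometry produces the symmetric KLR algebras. Fan and Li \cite{FL} constructed quotients and modules of quantum $\mathfrak{osp}(1|2)$ geometrically, by letting a Tate twist act as $\sqrt{-1}$; see also \cite{CFLW}. Their sheaves are those of the even theory, so the super sign appears in the Grothendieck group but not in the extension algebra. Likewise, Lusztig's folding gives the quantum groups of non-symmetric type but not their KLR algebras. Odd arc algebras were found in real Springer fibers by Eberhardt--Naisse--Wilbert \cite{ENW}. We have not found in the literature a realization of the odd nilHecke algebra as an extension algebra, nor a realization of KLR algebras that covers all symmetrizable types.

The main result of this paper is such a realization for every quiver Hecke superalgebra over $\C$. We keep Lusztig's induction diagram and replace perverse sheaves by matrix factorizations of a potential. An even vertex carries one loop $z$. An odd vertex carries two loops $z,\phi$ and contributes $\tr(z\phi^2)$ to the potential. The polynomials that define $R(\nu)$ couple the loops to the other arrows. Induction from the vertices produces an object $L_\nu$, and Theorem \ref{main} states that
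\[
R(\nu)\cong\Ext^*(L_\nu,L_\nu).
\]
The odd generators are now actual morphisms: the dot at an odd vertex is an odd square root of $z$. As a consequence, the negative half of the covering algebra is categorified geometrically, with $\pi$ acting as the parity shift of factorizations.

We then add a framing and pass to the stable locus, whose quotient is a smooth variety. There the extension algebra becomes the cyclotomic quotient (Theorem \ref{cyclotomic}). This gives a geometric categorification of highest weight modules of the whole covering algebra, in all symmetrizable types.

The last section concerns finite type. For a Dynkin quiver, Lusztig's construction reaches all simple equivariant perverse sheaves. We prove an analogue for every Dynkin type and for $\mathfrak{osp}(1|2n)$: the derived category of $R(\nu)$ is anti-equivalent to the category of {\it all} factorizations whose weights lie in a certain polytope (Theorem \ref{finite}).

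\subsection{}
Several tools come from elsewhere. The Hall product of matrix factorizations is P\u adurariu's \cite{P}. The polytope condition goes back to \v Spenko--Van den Bergh \cite{SV} and Halpern-Leistner--Sam \cite{HS}, and the categories it defines are quasi-BPS categories in the sense of P\u adurariu--Toda \cite{PT}. Potentials involving powers of loops were introduced for non-symmetric types in \cite{HeL,GLS}. They are used for quantum loop groups in \cite{VV23}, and potentials for loop superalgebras are studied in \cite{VV22,Bao,N}. Those works do not compute the extension algebras considered here. In simply laced type, categorical actions on coherent sheaves were constructed by Cautis--Kamnitzer--Licata \cite{CKL}.

Our results have two limits. We prove no decomposition theorem, and do not claim that the summands of $L_\nu$ give the canonical basis. Also, Theorem \ref{cyclotomic} requires the highest weight to be even at each odd vertex. This is the integrability condition for the Lie superalgebra, but it excludes some modules of the covering algebra.

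\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}

\subsection{}
A {\it super Cartan datum} is a finite set $I$ with a parity function $p:I\to\{0,1\}$ and a symmetric bilinear form on $\Z[I]$, subject to two conditions. The number $d_i=i\cdot i/2$ is a positive integer. For $i\ne j$, the number $i\cdot j/d_i$ is a nonpositive integer, which is even if $i$ is odd. The case $p=0$ is an arbitrary symmetrizable Cartan datum. We extend $p$ additively to $\Z[I]$.

Put $Q_{ii}=0$. For $i\neq j$, fix complex polynomials
\[
Q_{ij}(u,v)=Q_{ji}(v,u)=\sum_{k,l}t_{ij}^{kl}u^kv^l,\qquad Q_{ij}(1,0)\ne0,
\]
homogeneous of degree $-2\,i\cdot j$ when $\deg u=(1+p(i))\,i\cdot i$ and $\deg v=(1+p(j))\,j\cdot j$.

We use the monoidal form of the definition in \cite{KKT}; compare \cite{BE}. Consider the strict monoidal supercategory generated by objects $i\in I$ and morphisms $y:i\to i$ and $\tau:ij\to ji$, of degrees $i\cdot i$ and $-i\cdot j$ and of parities $p(i)$ and $p(i)p(j)$. Morphisms acting on disjoint letters commute up to the Koszul sign. On a word $\bi=i_1\cdots i_n$, write $y_k$ and $\tau_k$ for the generators in position $k$, and put $x_k=y_k^{1+p(i_k)}$. On the word $ij$, with $\epsilon=(-1)^{p(i)p(j)}$, we impose
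\begin{gather}
\tau y_1=\epsilon(y_2\tau-\delta_{ij}),\qquad \tau y_2=\epsilon y_1\tau+\delta_{ij},\tag{R1}\\
\tau^2=Q_{ij}(x_1,x_2).\tag{R2}
\end{gather}
On the word $ijk$ we impose
\begin{equation}
\tau_2\tau_1\tau_2-\tau_1\tau_2\tau_1=
\begin{cases}
\dfrac{Q_{ij}(x_3,x_2)-Q_{ij}(x_1,x_2)}{x_3-x_1}\,\gamma&\text{if }i=k\ne j,\\
0&\text{otherwise,}
\end{cases}\tag{R3}
\end{equation}
where $\gamma=1$ for $i$ even and $\gamma=(-1)^{p(j)}(y_3-y_1)$ for $i$ odd.

For $\nu\in\mathbb N[I]$, let $I^\nu$ be the set of words of weight $\nu$. The {\it quiver Hecke superalgebra} is $R(\nu)=\bigoplus_{\bi,\bj\in I^\nu}\Hom(\bi,\bj)$. Let $e(\bi)$ be the identity of $\bi$, and $P_\bi$ the skew polynomial ring in the $y_k$ on $\bi$. The ring $P_\bi$ is a domain in which the $x_k$ are central.

\subsection{}\label{algebra}
Modules are finitely generated graded left supermodules, and $\circ$ is their induction product. For $\Lambda\in\mathbb N^I$, let $R^\Lambda(\nu)$ be the quotient of $R(\nu)$ by the ideal generated by all $y_1^{\Lambda_{i_1}}e(\bi)$. Let $\mathsf F_i$ and $\mathsf E_i$ be induction and restriction between $R^\Lambda(\nu)$ and $R^\Lambda(\nu+i)$. We use the following facts, suppressing shifts of degree and parity.

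\begin{itemize}
\item[(1)] After a choice of reduced words, the $\tau_w$ with $w\bi=\bj$ form a basis of $e(\bj)R(\nu)e(\bi)$ as a left $P_\bj$-module \cite{KKT}. The polynomials in the $x_k$ that are symmetric in each color form a central subalgebra, over which $R(\nu)$ is finite.

\item[(2)] Induction is exact and preserves projectives. The only simple $R(ni)$-module is $\C\circ\cdots\circ\C$ \cite{HW,KKO13}.

\item[(3)] For an $R^\Lambda(\nu)$-module $N$, the natural surjection onto $\mathsf F_iN$ fits into an exact sequence of $R(\nu+i)$-modules
\[
0\to R(i)\circ N\to N\circ R(i)\to\mathsf F_iN\to0.
\]
If $d_i\Lambda_i<i\cdot\nu$, then $N$ is a direct summand of $\mathsf F_i\mathsf E_iN$. See \cite[\S\S8--9]{KKO13}, which extends \cite{KK}.

\item[(4)] The split Grothendieck groups of projective modules over $\bigoplus_\nu R(\nu)$ and $\bigopl_\nu R^\Lambda(\nu)$ are the $\Z[q^{\pm1},\pi]/(\pi^2-1)$-forms of the negative half $\mathbf f$ of the covering algebra and of its module $V(\Lambda)$, respectively \cite{HW,KKO14}.
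\end{itemize}

\subsection{}\label{mf}
We next recall matrix factorizations; see \cite{BFK} and \cite[\S2]{P}. Let $G$ be a reductive group, and let $G\times(\C^*)^2$ act on a smooth quasi-projective variety $X$. We call the two gradings the {\it $q$-degree} and the {\it cohomological degree}. Let $W$ be a $G$-invariant function of degree $(0,2)$. A {\it factorization} is a $\Z/2$-graded equivariant coherent sheaf with an odd $G$-equivariant operator $d$ of degree $(0,1)$ such that $d^2=W$. All signs are governed by the parity.

Let $\MF(X)$ be the derived category of factorizations. The functor $q$ raises $q$-degrees by one, and $\Pi$ changes the parity. The translation $[1]$ lowers cohomological degrees by one and changes the parity. We write $\Ext^h(M,N)$ for the morphisms of cohomological degree $h$, of all $q$-degrees and parities.

\begin{itemize}
\item[(1)] Every object has a representative with locally free terms. Derived pull-back, proper push-forward and tensor product are defined. Adjunction, base change and the projection formula hold.

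\item[(2)] A sheaf on $\{W=0\}$ is a factorization with $d=0$. If $W=fg$ and $f$ is not a zero divisor, then $\cO/(f)$ is isomorphic to
\[
K(f,g)=\cO\oplus\cO\xi,\qquad d\xi=f,\quad d1=g\xi .
\]

\item[(3)] Suppose that $X$ is a linear representation, and that some combination of the two degrees is positive on all coordinates. Then $\MF(X)$ is a Krull--Schmidt category, and $\Ext^*$ between free factorizations is the cohomology of the $G$-invariant $\Hom$ complex. Every $M$ has a {\it minimal model} with underlying module $\cO\otimes\overline M$, where $\overline M=H(M|_0)$. In particular, $M=0$ if and only if $\overline M=0$.

\item[(4)] In the situation of (3), differentiate $d^2=W$ along vectors $v,w\in X$. One derivative shows that $\partial_vW$ acts null-homotopically, by an equivariant homotopy if $v$ is $G$-invariant. Two derivatives show that, at a critical point $o$ of $W$, the operators $\partial_vd$ make $H(M|_o)$ a module over the Clifford algebra of the Hessian.
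\end{itemize}

\subsection{}\label{quiver}
We attach a quiver to the datum. Its vertex set is $I$. There is a loop $z_i$ at each vertex, and a second loop $\phi_i$ at each odd vertex. For $i\ne j$ there is an arrow $a_{ij}:i\to j$, and a second arrow $b_{ij}:i\to j$ unless $i$ and $j$ are both odd.

Let $V$ be an $I$-graded space of dimension $\nu$. Let $E_\nu$ be the space of representations on $V$, with its action of $G_\nu=\prod GL(V_i)$. The matrix entries of the arrows have degrees
\[
\begin{array}{ll}
\deg z_i=((1+p(i))\,i\cdot i,\,0),\quad&\deg\phi_i=(-i\cdot i,\,1),\\
\deg a_{ij}=(i\cdot j,\,1),&\deg b_{ij}=(0,1).
\end{array}
\]
The positivity condition in \ref{mf} (3) holds, and the potential
\begin{equation}\label{potential}
W=\sum_{i\text{ odd}}\tr(z_i\phi_i^2)+\sum_{\{i,j\},\,i\ne j}\Big(\sum_{k,l}t_{ij}^{kl}\tr(z_i^ka_{ji}z_j^la_{ij})+\tr(b_{ji}b_{ij})\Big)
\end{equation}
has degree $(0,2)$. Terms involving absent arrows are omitted. The arrows $b_{ij}$ vanish on the critical locus, and serve only to produce the correct signs.

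Let $r_{ij}$ be the number of arrows $i\to j$ other than $z_i$. We record that
\begin{equation}\label{numerics}
r_{ij}=r_{ji}\equiv p(i)p(j)\pmod 2,\qquad \sum_{a:\,i\to j}\deg a=(i\cdot j,\,r_{ij}).
\end{equation}
Put $r(\mu,\nu)=\sum r_{ij}\mu_i\nu_j$ and $r(\nu)=\frac12\big(r(\nu,\nu)-\sum r_{ii}\nu_i\big)$. Then $r(\mu+\nu)=r(\mu)+r(\nu)+r(\mu,\nu)$.

\subsection{}\label{hall}
Let $\nu=\nu'+\nu''$. Let $\widetilde E$ be the variety of pairs consisting of a point of $E_\nu$ and a subrepresentation $V'$ of dimension $\nu'$. With $V''=V/V'$, we have the diagram of stacks
\[
E_{\nu'}/G_{\nu'}\times E_{\nu''}/G_{\nu''}\xleftarrow{\ \kappa\ }\widetilde E/G_\nu\xrightarrow{\ \rho\ }E_\nu/G_\nu .
\]
Here $\kappa$ is smooth, $\rho$ is proper, and the potentials agree on $\widetilde E$. Write $V_{\rm odd}=\bigoplus_{j\text{ odd}}V_j$, and set
\begin{equation}\label{twist}
\cL=\cL(V',V'')=\det(V''_{\rm odd})^{\dim V'_{\rm odd}}\otimes\bigotimes_{p(i)p(j)=0}\det(V''_j)^{r_{ij}\dim V'_i}.
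\end{equation}
As a line bundle, this is $\bigotimes_{i,j}\det(V''_j)^{r_{ij}\nu'_i}$. We define
\[
\Ind N=\rho_*(\kappa^*N\otimes\cL),\qquad M'*M''=\Ind(M'\boxtimes M'').
\]
Without $\cL$, this is the monoidal product of \cite[Theorem 1.1]{P}. It remains monoidal with $\cL$, because each determinant in (\ref{twist}) is multiplicative in short exact sequences. We use these isomorphisms in the associativity constraint. Since $\boxtimes$ obeys the Koszul sign rule on morphisms, so does $*$.

\section{A geometric categorification of $\mathbf f$}\label{half}

\subsection{}\label{window}
For $0\le\mu\le\nu$, choose $V=U_1\oplus U_2$ with $\dim U_1=\mu$. Let $\lambda_\mu$ be the cocharacter of $G_\nu$ of weight $1$ on $U_1$ and weight $0$ on $U_2$. Its fixed locus in $E_\nu$ is $E_\mu\times E_{\nu-\mu}$.

Let $\cS_\nu\subset\MF(E_\nu)$ consist of the objects $M$ such that every $\lambda_\mu$ has weights at least $r(\mu)$ on $\overline M$, and $\lambda_\nu$ has weight exactly $r(\nu)$. This subcategory is closed under shifts, cones and summands. Applying the condition also to $U_2$, we see that the $\lambda_\mu$-weights of $\overline M$ lie in
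\begin{equation}\label{interval}
[\,r(\mu),\ r(\mu)+r(\mu,\nu-\mu)\,].
\end{equation}
On a product of spaces $E_{\nu'}\times E_{\nu''}$, we define $\cS_{\nu',\nu''}$ by imposing the condition in each factor.

For $M\in\cS_\nu$, let $\Res_{\mu,\nu-\mu}M$ be the summand of $M|_{E_\mu\times E_{\nu-\mu}}$ of $\lambda_\mu$-weight $r(\mu)$, tensored with $\cL(U_1,U_2)^{-1}$. It lies in $\cS_{\mu,\nu-\mu}$. For the first factor this is clear. For the second, use $\lambda_{\mu+\beta}$ and the identity $r(\mu+\beta)-r(\mu)-r(\mu,\beta)=r(\beta)$.

The functors $\Res$ are exact and transitive. Moreover, $\Res_{\mu,\nu-\mu}M\neq0$ exactly when the left end of (\ref{interval}) is a weight of $\overline M$, and $\Res_{\nu-\mu,\mu}M\ne0$ exactly when the right end is.

\begin{lem}\label{adjoint}
For $M\in\cS_\nu$ and $N\in\cS_{\nu',\nu''}$, there is a natural isomorphism
$\Ext^*(M,\Ind N)\cong\Ext^*(\Res_{\nu',\nu''}M,N)$.
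\end{lem}

\begin{proof}
Let $E^{\ge}\subset E_\nu$ consist of the representations preserving a fixed $V'$. Let $\mathfrak u$ be the nilradical of the Lie algebra of the stabilizer of $V'$. Use minimal models. By adjunction for $\rho$, the left side is computed by the $G_{\nu'}\times G_{\nu''}$-invariants of a complex with underlying space
\[
\textstyle\bigwedge\mathfrak u^*\otimes\C[E^{\ge}]\otimes\overline M{}^*\otimes\overline N\otimes\cL .
\]
The cocharacter $\lambda_{\nu'}$ has negative weights on $\mathfrak u^*$ and on the coordinates of $E^\ge$ normal to $E_{\nu'}\times E_{\nu''}$. It has weights at most $0$ on $\overline M{}^*\otimes\overline N\otimes\cL$. So its weight zero part is the complex computing the right side.
\end{proof}

\begin{prop}\label{mackey}
Let $N\in\cS_{\nu',\nu''}$. Then $\Ind N\in\cS_\nu$. The object $\Res_{\mu,\nu-\mu}\Ind N$ has a finite filtration, natural in $N$, indexed by the decompositions
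\begin{equation}\label{decomp}
\nu'=\alpha_1+\alpha_2,\qquad\nu''=\beta_1+\beta_2,\qquad\mu=\alpha_1+\beta_1 .
\end{equation}
Its subquotients are
\[
q^{\alpha_2\cdot\beta_1}\Pi^{p(\alpha_2)p(\beta_1)}
(\Ind_{\alpha_1,\beta_1}\boxtimes\Ind_{\alpha_2,\beta_2})
(\Res_{\alpha_1,\alpha_2}\boxtimes\Res_{\beta_1,\beta_2})N,
\]
where the two middle factors are interchanged before inducing. If $\mu=\nu'$, the term with $\alpha_2=\beta_1=0$ is a quotient, and the quotient map is the counit of Lemma \ref{adjoint}.
\end{prop}

\begin{proof}
Put $\lambda=\lambda_\mu$ and $E^\lambda=E_\mu\times E_{\nu-\mu}$. Let $\Gr$ be the variety of graded subspaces $V'\subset V$ of dimension $\nu'$. Then $\widetilde E\subset E_\nu\times\Gr$ is the zero locus of a regular section of
\[
\cN=\bigoplus_{a:\,i\to j}\Hom(V'_i,V''_j).
\]
Push $\kappa^*N\otimes\cL$ forward to $E_\nu\times\Gr$, and let $\mathcal F$ be the derived restriction of the result to $E^\lambda\times\Gr$. By base change, $(\Ind N)|_{E^\lambda}=R\Gamma(\Gr,\mathcal F)$.

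The components $Z$ of $\Gr^\lambda$ are indexed by (\ref{decomp}). Along $Z$ we have $V'=V'_1\oplus V'_2$ and $V''=V''_1\oplus V''_2$, with $\lambda$ of weight $1$ on the first summands and $0$ on the second. The normal bundle of $Z$ is the sum of the bundles of graded maps
\[
T^+=\Hom(V'_2,V''_1),\qquad T^-=\Hom(V'_1,V''_2),
\]
of weights $1$ and $-1$. Stratify $\Gr$ by the Bia\l ynicki-Birula cells with fibers $T^-$ and normal directions $T^+$. Local cohomology along these cells filters $R\Gamma(\Gr,\mathcal F)$. The contribution of the cell of $Z$ is filtered in turn, by order of pole along the cell and order of vanishing along $Z$. The subquotients are
\begin{equation}\label{cell}
R\Gamma\big(Z,\ \mathcal F|_Z\otimes\det T^+\otimes{\rm Sym}^k(T^+\oplus(T^-)^\vee)\big)[-\rk T^+],\qquad k\ge0.
\end{equation}

Next, $\widetilde E$ meets $E^\lambda\times Z$ in the product $\widetilde E_Z$ of the induction spaces for $(\alpha_1,\beta_1)$ and $(\alpha_2,\beta_2)$. The excess bundle is the part $\cN^+\oplus\cN^-$ of $\cN$ of nonzero weight. Hence $\mathcal F|_Z$ is filtered by the push-forwards from $\widetilde E_Z$ of
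\begin{equation}\label{excess}
\textstyle\kappa^*N\otimes\cL\otimes\bigwedge^l(\cN^+\oplus\cN^-)^\vee[l],\qquad l\ge0.
\end{equation}
These filtrations are functorial for vector bundles, so they apply termwise to factorizations with locally free terms. They are finite in each $\lambda$-weight.

The lowest weight in (\ref{cell}) and (\ref{excess}) requires $k=0$, the summand $\det(\cN^+)^\vee$ of the exterior algebra, and the lowest weight of $N$. Since $\rk\cN^+-\rk T^+=r(\alpha_2,\beta_1)$, all weights are at least
\[
r(\alpha_1)+r(\beta_1)+r(\nu',\beta_1)-r(\alpha_2,\beta_1)=r(\mu).
\]
The weight of $\lambda_\nu$ is $r(\nu')+r(\nu'')+r(\nu',\nu'')=r(\nu)$. Thus $\Ind N\in\cS_\nu$.

It remains to identify the part of weight $r(\mu)$. There $N$ contributes $(\Res\boxtimes\Res)N\otimes\cL(V'_1,V'_2)\otimes\cL(V''_1,V''_2)$. As $r$ is symmetric,
\[
\det T^+\otimes\det(\cN^+)^\vee\cong\cL(V''_1,V'_2)\otimes\cL(V'_2,V''_1)^{-1}.
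\]
Multiply these line bundles together with $\cL(V',V'')\otimes\cL(U_1,U_2)^{-1}$, and expand by bimultiplicativity. The result is $\cL(V'_1,V''_1)\otimes\cL(V'_2,V''_2)$, which is the twist in $\Ind\boxtimes\Ind$.

By (\ref{numerics}), the bundle $\det(\cN^+)^\vee$ carries the degree $(\alpha_2\cdot\beta_1,\,r(\alpha_2,\beta_1))$. The translation $[r(\alpha_2,\beta_1)]$ cancels its cohomological degree and leaves the parity $p(\alpha_2)p(\beta_1)$. This gives the stated subquotients.

Finally, if $\mu=\nu'$, the point $V'=U_1$ is the fixed component in the open cell. The counit is restriction to this point.
\end{proof}

\subsection{}\label{monomials}
We now define the analogues of Lusztig's complexes. For $i$ even, let $F_i$ be the structure sheaf of the line $E_i$. Then $\Ext^*(F_i,F_i)=\C[y]$ with $y=z_i$. For $i$ odd, let
\[
F_i=\cO/(\phi_i)\cong K(\phi_i,z_i\phi_i),\qquad y=\sqrt{-1}\,(\partial_\xi-z_i\xi).
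\]
The operator $y$ is odd, has degree $(i\cdot i,0)$, anticommutes with $d$, and satisfies $y^2=z_i$. The complex $\Hom(K(\phi_i,z_i\phi_i),\cO/(\phi_i))$ has zero differential and rank two over $\C[z_i]$. So again $\Ext^*(F_i,F_i)=\C[y]$.

For $\bi\in I^\nu$, put
\[
F_\bi=F_{i_1}\boxtimes\cdots\boxtimes F_{i_n},\qquad
L_\bi=F_{i_1}*\cdots*F_{i_n},\qquad L_\nu=\bigoplus_{\bi\in I^\nu}L_\bi .
\]
Then $L_\nu\in\cS_\nu$, and $\Ext^*(F_\bi,F_\bi)=P_\bi$ lies in cohomological degree $0$. Let $\cE(\nu)=\Ext^*(L_\nu,L_\nu)$. By functoriality, $P_\bi$ acts on $L_\bi$.

\begin{cor}\label{free}
The left $P_\bj$-module $\Ext^*(L_\bi,L_\bj)$ is free. It has a basis indexed by the $w$ with $w\bi=\bj$, whose elements have cohomological degree $0$ and the $q$-degrees and parities of the $\tau_w$. Every nonzero polynomial in the $x_k$ can be cancelled on either side in $\Ext^*(L_\bi,L_\bj)$.
\end{cor}

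\begin{proof}
Iterating Proposition \ref{mackey}, we filter $\Res_\bj L_\bi$ with subquotients $q^{-\deg\tau_w}\Pi^{p(\tau_w)}F_\bj$. The filtration splits, as $\Ext^1(F_\bj,F_\bj)=0$. Now apply Lemma \ref{adjoint}.

The invariant functions of the loops $z_i$ act centrally. On $L_\bi$ they act as the polynomials in the $x_k$ that are symmetric in each color. Every nonzero polynomial divides a nonzero symmetric one, so the last claim follows from freeness.
\end{proof}

\begin{lem}\label{distinct}
For $i\ne j$ there are morphisms $\tau:L_{ij}\to L_{ji}$, of degree $(-i\cdot j,0)$ and parity $p(i)p(j)$, satisfying {\rm(R1)} and {\rm(R2)}. They satisfy {\rm(R3)} on words with three distinct letters.
\end{lem}

\begin{proof}
In weight $i+j$, the space $\widetilde E$ is the subspace $\{a_{ij}=b_{ij}=0\}$. So $L_{ij}=F_{ij}\otimes K_{ij}$, where
\[
K_{ij}=K(a_{ij},Q_{ij}a_{ji})\otimes K(b_{ij},b_{ji})\otimes V_j^{\otimes r_{ij}} .
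\]
Here $Q_{ij}=Q_{ij}(z_i,z_j)$, and the middle factor is absent if $i$ and $j$ are both odd. The formulas $\sigma(\xi)=1$ and $\sigma(1)=-Q\xi$ define an odd closed map
\[
\sigma:K(f,Qg)\to K(g,Qf),\qquad\text{with }\sigma^2=-Q .
\]
Let $\sigma_{ij}:K_{ij}\to K_{ji}$ be $\sqrt{-1}\,\sigma$ if $r_{ij}=1$, and $\sqrt{-1}\,\sigma\otimes\sigma$ if $r_{ij}=2$. The twists by $V_j$ and $V_i$ make it equivariant. It has the required degree and parity, and $\sigma_{ji}\sigma_{ij}=Q_{ij}$.

Let $\tau$ be the tensor product of $\sigma_{ij}$ with the symmetry $F_{ij}\cong F_{ji}$. Then (R2) holds, and (R1) is the Koszul sign rule.

Let $i,j,k$ be distinct, and put $\varepsilon=(-1)^{p(i)p(j)p(k)}$. We have $L_{ijk}=F_{ijk}\otimes K_{ij}\otimes K_{ik}\otimes K_{jk}$, and similarly for the other orderings. Up to the symmetries, $\tau_1$ is the map $\sigma$ for the first two letters, and $\tau_2$ is $\varepsilon$ times the map $\sigma$ for the last two. The sign comes from (\ref{twist}): when all three letters are odd, the identifications of $\det(V_j\oplus V_k)$ with $V_j\otimes V_k$ and $V_k\otimes V_j$ differ by $-1$. Hence
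\[
\tau_1\tau_2\tau_1=\varepsilon\,\sigma_{jk}\sigma_{ik}\sigma_{ij},\qquad
\tau_2\tau_1\tau_2=\sigma_{ij}\sigma_{ik}\sigma_{jk}.
\]
The three maps act on different tensor factors and have parities $p(j)p(k)$, $p(i)p(k)$ and $p(i)p(j)$. Reversing their order gives the sign $\varepsilon^3=\varepsilon$. This proves (R3).
\end{proof}

\begin{lem}\label{equal}
There is a morphism $\tau:L_{ii}\to L_{ii}$, of degree $(-i\cdot i,0)$ and parity $p(i)$, satisfying {\rm(R1)} and {\rm(R2)}.
\end{lem}

\begin{proof}
We first show that $L_{ii}$ is the direct sum of an object and a shift of that object. If $i$ is even, $L_{ii}$ is the push-forward of the structure sheaf of the Grothendieck--Springer resolution of $\mathfrak{gl}_2$. This is $\cO\oplus q^{i\cdot i}\cO$.

Let $i$ be odd, and drop it from the notation. Consider
\[
Y=\{(z,\phi,V')\mid\dim V'=1,\ \phi V\subset V',\ \phi V'=0\},
\]
with its projection $\rho$ to $E_{2i}$. The potential vanishes on $Y$. The object $L_{ii}$ is the push-forward of the restriction of $V''$ to the divisor $\{zV'\subset V'\}$. Hence it is the cone of
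\[
z:\rho_*V'\to\rho_*V''.
\]
The map $\phi:V''\to V'$ is injective on $Y$. Its cokernel is $\cO(-1)$ on $\{\phi=0\}=\mathfrak{gl}_2\times\mathbb P^1$, whose push-forward is zero. So $\phi$ identifies $\rho_*V''$ with a shift of $\rho_*V'$. Under this identification, $z$ becomes multiplication by $\tr(\phi z)$. But $2\tr(\phi z)$ is the derivative of $W$ along the invariant vector $\phi={\rm id}$. It acts by zero, by \ref{mf} (4), so the cone splits.

In both cases, $\cE(2i)$ is therefore a ring of $2\times2$ matrices. By Corollary \ref{free}, $\cE(2i)=P\oplus P\tau$, where $P=P_{ii}$ and $\tau$ spans the part of lowest degree $-i\cdot i$. In particular $\tau^2=0$.

Put $s=(-1)^{p(i)}$. By the naturality in Proposition \ref{mackey}, the $P$-bimodule $\cE(2i)/P$ is generated by the symmetry of $F_i\boxtimes F_i$, shifted by $q^{i\cdot i}\Pi^{p(i)}$. The Koszul sign rule and a comparison of degrees give
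\[
\tau y_1=sy_2\tau+c,\qquad\tau y_2=sy_1\tau+c',\qquad c,c'\in\C.
\]
Expanding $\tau^2y_1=0$ gives $c=-sc'$. If $c'=0$, then $P\tau$ is a two-sided ideal with quotient the domain $P$. This is impossible in a ring of $2\times2$ matrices. Rescaling $\tau$ so that $c'=1$, we obtain (R1).
\end{proof}

\begin{lem}\label{braid}
The morphisms $y$ and $\tau$ satisfy {\rm(R3)} on all words.
\end{lem}

\begin{proof}
Put $s=(-1)^{p(i)}$, and consider first the word $iij$, allowing $j=i$. By Corollary \ref{free}, both $\tau_1\tau_2\tau_1$ and $\tau_2\tau_1\tau_2$ lie in the lowest degree of $\Ext^*(L_{iij},L_{jii})$, which is one-dimensional. By (R1) and (R2), the linear map $u\mapsto uy_1-sy_3u$ sends both of them to $-s\tau_1\tau_2$. So they are equal, provided that $\tau_1\tau_2\ne0$.

For $j\ne i$, this holds because $\tau_2\tau_1\cdot\tau_1\tau_2$ is a nonzero polynomial. For $j=i$, it holds because $\tau_1\tau_2y_2-y_3\tau_1\tau_2=-s\tau_1$, and $\tau_1\ne0$ by (R1).

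On the word $jii$ the argument is the same, with the map $u\mapsto uy_3-sy_1u$. It sends both products to $\tau_2\tau_1$.

It remains to treat $iji$ with $j\ne i$. Compose with $\tau_1:L_{jii}\to L_{iji}$. By the case of $jii$ and (R2),
\begin{equation}\label{iji}
(\tau_2\tau_1\tau_2-\tau_1\tau_2\tau_1)\tau_1
=Q_{ij}(x_3,x_2)\tau_1\tau_2-\tau_1\tau_2\,Q_{ij}(x_2,x_1).
\end{equation}
On $jii$, relation (R1) gives, for any polynomial $f$,
\[
\tau_2f(x_2)=f(x_3)\tau_2+\frac{f(x_2)-f(x_3)}{x_2-x_3}\,\gamma',
\]
where $\gamma'=-1$ for $i$ even and $\gamma'=y_2-y_3$ for $i$ odd. Since $\tau_1\gamma'=-\gamma\tau_1$, the right side of (\ref{iji}) is the right side of (R3) composed with $\tau_1$. By (R2) and Corollary \ref{free}, we may cancel $\tau_1$.
\end{proof}

\begin{thm}\label{main}
For every super Cartan datum and every choice of the polynomials $Q_{ij}$, the morphisms $y$ and $\tau$ define an isomorphism of graded superalgebras
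\[
R(\nu)\xrightarrow{\ \sim\ }\Ext^*(L_\nu,L_\nu).
\]
The right side is concentrated in cohomological degree $0$.
\end{thm}

\begin{proof}
By Lemmas \ref{distinct}--\ref{braid} and \ref{hall}, we have a homomorphism $R(\nu)\to\cE(\nu)$. By \ref{algebra} (1) and Corollary \ref{free}, the two sides have the same finite dimension in each degree. So it suffices to prove injectivity.

On a word $\bi$, put $\varphi_k=\tau_k$ if $i_k\ne i_{k+1}$, and $\varphi_k=\tau_kx_k-x_k\tau_k$ otherwise. The relations give $\varphi_kx_l=x_{s_k(l)}\varphi_k$. They also show that $\varphi_k^2$ is $Q_{i_ki_{k+1}}(x_k,x_{k+1})$, or $1$, or $x_k+x_{k+1}$, according as the two letters are distinct, equal and even, or equal and odd.

For each $w$ with $w\bi=\bj$, let $\varphi_w$ be the product of the $\varphi_k$ along a reduced word. Its image in $\Ext^*(L_\bi,L_\bj)$ is nonzero, since composing with the reversed product gives a nonzero polynomial. Moreover $\varphi_wx_l=x_{w(l)}\varphi_w$. These images are linearly independent over $P_\bj$. Indeed, take a shortest nontrivial relation, multiply it on the right by a suitable $x_l$, and subtract a left multiple of it to obtain a shorter one.

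So $e(\bj)R(\nu)e(\bi)$ and its image have the same rank over $P_\bj$. The kernel is then a torsion submodule of a free module, and is zero.
\end{proof}

Let $\mathcal P_\nu$ consist of the direct summands of finite sums of objects $q^a\Pi^bL_\bi$. Let $\mathcal Q_\nu\subset\cS_\nu$ be the triangulated subcategory that it generates.

\begin{cor}\label{equivalence}
The functor $\mathbb H=\Ext^*(-,L_\nu)$ is an anti-equivalence from $\mathcal P_\nu$ to the projective $R(\nu)$-modules. It extends to an anti-equivalence from $\mathcal Q_\nu$ to the perfect complexes. On the categories $\mathcal P_\nu$, it takes $*$ to induction and $\Res$ to restriction. In particular, the split Grothendieck group of $\bigoplus_\nu\mathcal P_\nu$ is the integral form of $\mathbf f$, with $\pi$ acting by $\Pi$.
\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{main}. The second follows from the vanishing of $\Ext^h(L_\nu,L_\nu)$ for $h\ne0$ and \cite{Ke}. The isomorphisms of Theorem \ref{main} respect concatenation of words, so $*$ corresponds to induction. The same vanishing splits the filtration of $\Res L_\bi$ given by Proposition \ref{mackey}, and Lemma \ref{adjoint} identifies $\Res$ with restriction. Now use \ref{algebra} (4).
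\end{proof}

\section{A geometric categorification of highest weight modules}

\subsection{}
Fix $\Lambda\in\mathbb N^I$ such that $\Lambda_i$ is even whenever $i$ is odd. Add an even vertex $\infty$ to $I$, with
\[
\infty\cdot\infty=2,\qquad i\cdot\infty=-d_i\Lambda_i,\qquad
Q_{i\infty}(u,v)=u^{\Lambda_i/(1+p(i))}+v^{d_i\Lambda_i}.
\]
This is again a super Cartan datum. For $\nu\in\mathbb N[I]$, let $E^\Lambda_\nu$ be the hyperplane $\{z_\infty=0\}$ in $E_{\nu+\infty}$.

Call a point of $E^\Lambda_\nu$ {\it stable} if every nonzero subrepresentation contains $V_\infty$. The group $G_\nu$ acts freely on the stable locus, and the quotient
\[
\mathfrak M(\nu,\Lambda)=E^{\Lambda,s}_\nu/G_\nu
\]
is a smooth quasi-projective variety. The potential descends to it.

In this section, $L_\bj$ denotes the restriction to $E^\Lambda_\nu$ of the object attached to a word $\bj$ of weight $\nu+\infty$. Equivalently, it is the Hall product for the quiver with the loop $z_\infty$ deleted. Since $\dim V_\infty=1$, the proofs of Lemma \ref{adjoint} and Proposition \ref{mackey} apply to this quiver unchanged. Put
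\[
L^\Lambda_\nu=\bigoplus_{\bi\in I^\nu}L_{\infty\bi}.
\]
Its restriction to the stable locus descends to $\mathfrak M(\nu,\Lambda)$.

The dot $y_\infty$ on the letter $\infty$ is central in $R(\nu+\infty)$ and is not a zero divisor. Under Theorem \ref{main} it is the function $z_\infty$. So the extension algebra of $\bigoplus_\bj L_\bj$ on $E^\Lambda_\nu$ is
\[
\bar R=R(\nu+\infty)/(y_\infty).
\]
As in Corollary \ref{equivalence}, we obtain an anti-equivalence $\mathbb H$ from the category generated by the $L_\bj$ to the perfect complexes over $\bar R$.

Call a word {\it unstable} if it does not begin with $\infty$. Let $J\subset\bar R$ be the ideal generated by the $e(\bj)$ with $\bj$ unstable, and put $e=\sum_{\bi\in I^\nu} e(\infty\bi)$. The first part of the next lemma is the super version of an observation of Webster \cite{W}.

\begin{lem}\label{resolution}
We have $e\bar Re=R(\nu)$ and $\bar R/J=R^\Lambda(\nu)$. Each module $Je(\infty\bi)$ has a finite resolution by finite sums of shifts of the modules $\bar Re(\bj)$ with $\bj$ unstable.
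\end{lem}

\begin{proof}
The first equality follows from \ref{algebra} (1). Suppose that $k\ge1$ letters precede $\infty$ in $\bj$. By the same basis theorem, $e(\bj)\bar Re$ is spanned by $\tau_k\cdots\tau_1R(\nu)$, and $e\bar Re(\bj)$ is spanned by $R(\nu)\tau_1\cdots\tau_k$. On $\infty\bi$, the product $\tau_1\cdots\tau_k\tau_k\cdots\tau_1$ is a nonzero scalar times $\prod_{l\le k}y_l^{\Lambda_{i_l}}$, where the dots are numbered as in $R(\nu)$. So $eJe$ is the cyclotomic ideal, which gives the second equality.

The algebra $\bar R/J$ is also the cyclotomic quotient of $R(\nu+\infty)$ for the fundamental weight of $\infty$. Thus \ref{algebra} (3) applies to it. We prove the last claim by induction on the length of $\bi$, the empty word being trivial.

Write $\bi=\bi'i$ and $N=(\bar R/J)e(\infty\bi')$. The map $\bar Re(\infty\bi)\to(\bar R/J)e(\infty\bi)$ is the composite of the surjections
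\[
\bar Re(\infty\bi')\circ R(i)\to N\circ R(i)\to\mathsf F_iN .
\]
Their kernels are $Je(\infty\bi')\circ R(i)$ and a shift of $R(i)\circ N$. The first has a resolution of the required kind, by the induction hypothesis and the exactness of $\circ$. By the same hypothesis, $N$ has a finite resolution by sums of shifts of modules $\bar Re(\bj)$. Every word $i\bj$ is unstable, so the second kernel also has a resolution of the required kind. The horseshoe lemma completes the proof.
\end{proof}

\begin{thm}\label{cyclotomic}
Restriction to the stable locus induces an isomorphism
\[
R^\Lambda(\nu)\xrightarrow{\ \sim\ }\Ext^*_{\mathfrak M(\nu,\Lambda)}(L^\Lambda_\nu,L^\Lambda_\nu).
\]
\end{thm}

\begin{proof}
By Lemma \ref{resolution}, $\bar R/J$ is a perfect $\bar R$-module. Let $C$ be the object with $\mathbb H(C)=\bar R/J$. The surjection $\bar Re\to\bar R/J$ gives a morphism $C\to L^\Lambda_\nu$. Its cone is an iterated extension of shifts of the $L_\bj$ with $\bj$ unstable.

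Such an $L_\bj$ is supported on representations having a subrepresentation of dimension $j_1\in I$. Hence $C\to L^\Lambda_\nu$ is an isomorphism on the stable locus. Also $\Ext^*(C,L_\bj)=e(\bj)\bar R/J=0$ for unstable $\bj$. Therefore
\begin{equation}\label{endC}
\Ext^*(C,C)\cong\Ext^*(C,L^\Lambda_\nu)=R^\Lambda(\nu),
\end{equation}
and the map to this space from $\Ext^*(L^\Lambda_\nu,L^\Lambda_\nu)=R(\nu)$ is the quotient map. It remains to show that restriction to the stable locus does not change $\Ext^*(C,C)$.

Let $0<\mu\le\nu$. By Proposition \ref{mackey}, $\Res_{\mu,\nu+\infty-\mu}C$ lies in the thick subcategory generated by the shifts of the $L_{\bj'}\boxtimes L_{\bj''}$ with $\bj'\in I^\mu$. By Lemma \ref{adjoint}, it has no nonzero morphism to any of them, since $\bj'\bj''$ is unstable. So it is zero. Thus the $\lambda_\mu$-weights of $\overline C$ avoid the left end of (\ref{interval}). It follows that the $\lambda_\mu$-weights of $\overline C{}^*\otimes\overline C$ have absolute value less than
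\[
\eta_\mu=r(\mu,\nu+\infty-\mu).
\]

We now use the quantization theorem of Teleman \cite{T}; see also \cite{HL}. It says the following. Let $E$ be a representation of a reductive group $G$. For each Kempf--Ness stratum of the unstable locus, let $\lambda$ be its cocharacter and $\eta$ the absolute value of the $\lambda$-weight of the determinant of its normal bundle. Suppose that, for every stratum, the $\lambda$-weights of a representation $\Gamma$ have absolute value less than $\eta$. Then
\[
R\Gamma(E,\cO\otimes\Gamma)^G\cong R\Gamma(E^{ss},\cO\otimes\Gamma)^G .
\]

In our case, the strata are indexed by the dimension $\mu\ne0$ of the largest subrepresentation not containing $V_\infty$. The cocharacter is $\lambda_\mu$. The normal bundle has rank $\eta_\mu$, and $\lambda_\mu$ acts on it with weight $-1$. So the theorem applies to the terms of the endomorphism complex of the minimal model of $C$.

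Finally, the scalars in $G_{\nu+\infty}$ act trivially on this complex. Its invariants under $G_{\nu+\infty}$ and under $G_\nu$ therefore agree, and it computes $\Ext^*$ on $\mathfrak M(\nu,\Lambda)$.
\end{proof}

\subsection{}
A nonzero subrepresentation of a stable representation is stable. So $M\mapsto M*F_i$ descends to a functor
\[
\MF(\mathfrak M(\nu,\Lambda))\to\MF(\mathfrak M(\nu+i,\Lambda)),
\]
given by a Hecke correspondence. It sends $L_{\infty\bi}$ to $L_{\infty\bi i}$, compatibly with $y$ and $\tau$. Under Theorem \ref{cyclotomic} it therefore corresponds to $\mathsf F_i$. Together with \ref{algebra} (4), this gives the following.

\begin{cor}
Consider the additive categories generated by the summands of shifts of the $L^\Lambda_\nu$ on the varieties $\mathfrak M(\nu,\Lambda)$. The sum of their split Grothendieck groups is the integral form of $V(\Lambda)$. The generators of the covering algebra act, up to shifts, by the Hecke functors and by their adjoints between these categories.
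\end{cor}

\begin{rem}
For one odd vertex, $R^\Lambda(ni)$ is a matrix algebra over the odd cohomology ring of the Grassmannian of $n$-planes in $\Lambda$-space \cite[\S5]{EKL}. For even $\Lambda$, this ring is thus the extension algebra of a matrix factorization on a smooth variety.
\end{rem}

\section{Finite type and derived categories}

\subsection{}
We return to the quiver of \ref{quiver} and compare $\mathcal Q_\nu$ with $\cS_\nu$. The key step holds in every type. It is an analogue, for arbitrary objects of $\cS_\nu$, of the crystal inequality $\varepsilon_i+\varepsilon_i^*+\langle h_i,{\rm wt}\rangle\ge0$ of Kashiwara--Saito \cite{KS}.

\begin{prop}\label{inequality}
Let $M\in\cS_\nu$ be nonzero, and suppose that $i\cdot\nu>0$. Then $\Res_{i,\nu-i}M\ne0$ or $\Res_{\nu-i,i}M\ne0$.
\end{prop}

\begin{proof}
Suppose that both vanish. Put $X=F_i*M$ and $Y=M*F_i$. By Proposition \ref{mackey}, up to parity shifts,
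\[
\begin{array}{ll}
\Res_{i,\nu}X\cong F_i\boxtimes M,\quad&\Res_{\nu,i}X\cong q^{i\cdot\nu}M\boxtimes F_i,\\
\Res_{\nu,i}Y\cong M\boxtimes F_i,&\Res_{i,\nu}Y\cong q^{i\cdot\nu}F_i\boxtimes M,
\end{array}
\]
and the isomorphisms in the left column are counits. By Lemma \ref{adjoint}, the right column gives morphisms $f:X\to Y$ and $g:Y\to X$ of degree $(-i\cdot\nu,0)$. By construction, $\Res_{\nu,i}f$ and $\Res_{i,\nu}g$ are isomorphisms.

Let $o\in E_{\nu+i}$ be the point at which $z_i$ is an idempotent of rank one and all other arrows are zero. It is a critical point of $W$. It is fixed by the cocharacter $\lambda=\lambda_i$ that scales the image of $z_i$. We claim that, for $C\in\cS_{\nu+i}$,
\begin{equation}\label{claim}
H(C|_o)\ne0\quad\Longrightarrow\quad\Res_{i,\nu}C\ne0\ \text{ and }\ \Res_{\nu,i}C\ne0 .
\end{equation}

Let $N^\pm\subset E_{\nu+i}$ be the spaces of $\lambda$-weight $\pm1$ in the arrows other than the loops $z_j$. Each has dimension $r(i,\nu)$ and is isotropic for the Hessian at $o$. By (\ref{potential}) and the condition $Q_{ij}(1,0)\ne0$, the Hessian pairs them perfectly. So the Clifford algebra of $N^+\oplus N^-$ is a matrix algebra. The product of a basis of $N^+$ is a nonzero element of it, and hence acts nontrivially on the nonzero module $H(C|_o)$ of \ref{mf} (4).

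Thus $H(C|_o)$ has two $\lambda$-weights that differ by $r(i,\nu)$. These are weights of $\overline C$, so they are the two ends of the interval (\ref{interval}). This proves (\ref{claim}).

Applying (\ref{claim}) to the cones of $f$ and $g$, we see that $gf$ is invertible on $H(X|_o)$. This space is nonzero, because its part of $\lambda$-weight $0$ is $H((F_i\boxtimes M)|_o)=F_i|_{z_i=1,\,\phi_i=0}\otimes\overline M$.

On the other hand, the $q$-degrees of $\Ext^0(X,X)$ are bounded below. Indeed, the only coordinates of cohomological degree $0$ are the entries of the loops $z_j$, and they have positive $q$-degree. All other coordinates have cohomological degree $1$. Since $gf$ has negative $q$-degree, it is nilpotent. This is a contradiction.
\end{proof}

From now on, the datum is of {\it finite type}, meaning that its form is positive definite. Its components are then Dynkin diagrams with even vertices, or diagrams of $\mathfrak{osp}(1|2n)$. For every $\nu\ne0$ there is an $i$ with $i\cdot\nu>0$.

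For even data, the next lemma is due to Kato \cite{Ka} and McNamara \cite{M}. We give a proof that also covers the odd case.

\begin{lem}\label{gldim}
In finite type, every $R(\nu)$-module has a finite projective resolution.
\end{lem}

\begin{proof}
The algebra $R(\nu)$ is finite over a positively graded central subalgebra, so it suffices to treat a simple module $S$. We use induction on the height of $\nu$, the case $R(i)=\C[y]$ being clear. By the induction hypothesis and \ref{algebra} (2), a module induced from finite-dimensional modules of smaller nonzero weights has a finite projective resolution. This settles the case $\nu\in\mathbb Ni$.

In the other cases, choose $i$ with $i\cdot\nu>0$. Let $k$ be maximal such that $e(\bj)S\ne0$ for some word $\bj$ beginning with $k$ letters $i$. We use a second induction on $k$.

Suppose that $k>0$. Let $N$ be the restriction of $S$ to $R(ki)\otimes R(\nu-ki)$. The module induced from $N$ maps onto $S$. By the basis theorem and the maximality of $k$, this map is an isomorphism on the words beginning with $k$ letters $i$. So the composition factors of its kernel have smaller $k$, and $S$ has a finite projective resolution.

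Suppose that $k=0$. Then $S$ is an $R^\Lambda(\nu)$-module, where $\Lambda_i=0$ and the other $\Lambda_j$ are large. By \ref{algebra} (3), $S$ is a summand of $\mathsf F_i\mathsf E_iS$, which is the cokernel of an injection $R(i)\circ\mathsf E_iS\to\mathsf E_iS\circ R(i)$. Both terms have finite projective resolutions, by the first induction. Hence so does $S$.
\end{proof}

\begin{thm}\label{finite}
In finite type, $\mathcal Q_\nu=\cS_\nu$. Hence $\cS_\nu$ is anti-equivalent to the bounded derived category of finitely generated graded $R(\nu)$-supermodules.
\end{thm}

\begin{proof}
Let $M\in\cS_\nu$ be nonzero. We first show that $\Res_\bj M\ne0$ for some word $\bj$, by induction on the height of $\nu$. By Proposition \ref{inequality}, $\Res_{i,\nu-i}M$ or $\Res_{\nu-i,i}M$ is nonzero for some $i$. Restricting the factor $E_i$ to its origin gives a nonzero object of $\cS_{\nu-i}$. Now apply the induction hypothesis and the transitivity of $\Res$.

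By Lemma \ref{adjoint}, $\Ext^*(M,L_\bj)=\Ext^*(\Res_\bj M,F_\bj)$. This is the cohomology of the dual of $\Res_\bj M$ restricted to $\{\phi=0\}$, which is a finite complex of free modules over the polynomial ring in the $x_k$. So it is finitely generated. It is nonzero when $\Res_\bj M\ne0$, since the fiber of the complex at the origin then has nonzero cohomology. Thus $\mathbb H(M)=\Ext^*(M,L_\nu)$ is a finitely generated $R(\nu)$-module, and it vanishes only for $M=0$.

Choose a projective cover of $\mathbb H(M)$ in each cohomological degree. By Corollary \ref{equivalence}, it is induced by a morphism $M\to P$, where $P$ is a finite sum of translates of objects of $\mathcal P_\nu$. The functor $\mathbb H$ takes the cone of this morphism to the kernel of the cover. By Lemma \ref{gldim}, after finitely many such steps we reach an object killed by $\mathbb H$, and this object is zero. So $M\in\mathcal Q_\nu$.

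The last statement follows from Corollary \ref{equivalence} and Lemma \ref{gldim}.
\end{proof}

\subsection{}
For $\mathfrak{osp}(1|2)$, the results take the following form. Let $GL_n$ act by conjugation on pairs $(z,\phi)$ of $n\times n$ matrices. Consider the graded equivariant matrix factorizations of $\tr(z\phi^2)$ on modules $\cO\otimes\Gamma$, where the weights of $\Gamma$ lie in the convex hull of the permutations of $(0,1,\dots,n-1)$. Their homotopy category is anti-equivalent to the bounded derived category of the odd nilHecke algebra on $n$ strands. Under this anti-equivalence, the Hall product of $n$ copies of $K(\phi,z\phi)$ corresponds to the regular module.

\end{document}
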